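\documentclass[11pt]{article}
\usepackage{amsfonts, amsthm, amssymb, amsmath}
\usepackage{hyperref}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\HH{\mathbb{H}}
\def\Z{\mathbb{Z}}
\def\EE{\mathbb{E}}
\def\E{\mathcal{E}}
\def\X{\mathcal{X}}
\def\B{\mathcal{B}}
\def\gm{\mathfrak{m}}
\def\Db{\overline{D}}
\def\from{\colon}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\set}[1]{\{ #1 \}}
\newcommand{\jap}[1]{\langle #1 \rangle}

\numberwithin{equation}{subsection}
\newtheorem{Theorem}{Theorem}[subsection]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[Theorem]{Definition}

\title{Fourier restriction for quadratic surfaces\\ of higher codimension}
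\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $S\subset\R^n$ be the graph, over a cube, of $n-k$ real quadratic forms in $k$ variables. We show that if $S$ has codimension two and is well curved in the sense of Christ, then its Fourier extension operator maps $L^{2n/k}$ into $L^p$ for every $p>2n/k$. This range is optimal, and it settles the restriction conjecture for these surfaces off the scaling line. The same estimate holds for well curved surfaces of any codimension whose Hessians can be made triangular simultaneously. Examples include the complex paraboloid in every dimension. The proof attaches to a function on $S$ a closed form in a twisted quaternionic Dolbeault complex. The Hodge--Riemann relations then bound weighted $L^2$ norms of its Fourier transform by Monge--Amp\`ere masses on the normal planes of $S$, and we estimate these masses by a slicing inequality for capacity.
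\end{abstract}

\section{Introduction}
Let $\Phi\from\R^k\to\R^\ell$ be an $\ell$-tuple of quadratic forms, and let $n=k+\ell$. The extension operator of the graph $S$ of $\Phi$ is
\[ \E f(x,t)=\int f(\eta)e^{i(x\cdot\eta+t\cdot\Phi(\eta))}\,d\eta,\qquad (x,t)\in\R^k\times\R^\ell, \]
where $f$ is supported in $[-1,1]^k$. The restriction problem asks for the $L^p$ estimates which $\E$ satisfies. It is well known that there are none for $p\leq 2n/k$, even if $f$ is smooth. Write $t\cdot\Phi(\eta)=\frac12\eta\cdot M(t)\eta$ with $M(t)$ symmetric. The role of the Gaussian curvature is played by the polynomial $P(t)=\det M(t)$, and $S$ is called {\em well curved} if $\abs{P}^{-c}$ is locally integrable for $0<c<\ell/k$. In codimension two this means that $P$ is nonzero and has no linear factor of multiplicity greater than $k/2$. Christ \cite{Christ} (for $\ell=2$) and Mockenhaupt \cite{Mockenhaupt} show that for such surfaces $\E$ maps $L^2$ to $L^p$ when $p>2+4\ell/k$. The restriction conjecture predicts the range $p>2n/k=2+2\ell/k$ for bounded $f$; see \cite{Mockenhaupt} and \cite{BLL}.

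We prove this conjecture for all well curved quadratic surfaces of codimension two. Our main result (Thm.~\ref{mainthm}) is the estimate
\[ \norm{\E f}_{L^p(\R^n)}\leq C_p\norm{f}_{L^{2n/k}},\qquad p>2n/k. \]
It holds in any codimension, provided that $S$ is well curved and that $M$ is triangular in the sense of Defn.~\ref{triangular}. The second condition follows from the first when $\ell\leq 2$. By interpolation, $\E$ maps $L^{p_1}$ to $L^p$ whenever $p>2n/k$ and $(k+2\ell)/p<k(1-1/p_1)$. In view of Knapp's example, only the case of equality in the last condition is left undecided.

Here are three examples. For the complex paraboloid $w\mapsto w_1^2+\dots+w_{d-1}^2$ in $\C^d$ we obtain the range $p>2d/(d-1)$, the same as for the real paraboloid in $\R^d$. For a diagonal system $\Phi(\eta)=\sum_j\eta_j^2v_j$, where $k\geq\ell$ and any $\ell$ of the vectors $v_j\in\R^\ell$ are independent, we obtain $p>2n/k$. For $\ell=1$ we obtain Stein's conjectured range for paraboloids of every signature.

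For $\ell\geq 3$ some hypothesis beyond curvature is necessary. Suppose that $M(t)^2=\abs{t}^2$, as happens for Clifford modules, so that $\abs{P(t)}=\abs{t}^k$. Let $f$ be a bump function times $e^{iR\abs{\eta}^2/2}$. When $\abs{t}=R+O(1)$, half of the eigenvalues of $R+M(t)$ are bounded, and $\E f(\cdot,t)$ concentrates on a set of measure $O(R^{k/2})$. This forces $p\geq 2+4(\ell-1)/k$, which exceeds $2n/k$. We do not know the correct exponent for a general quadratic surface of codimension three or more.

Partial ranges in higher codimension have been obtained by Bak, Lee and Lee \cite{BLL}, by Lee and Lee \cite{LeeLee} for complex hypersurfaces, by Guo and Oh \cite{GuoOh} for $(k,\ell)=(3,2)$, and by Gan, Guth and Oh \cite{GGO}. To our knowledge, the full range in codimension two was known only for $k=2$, where the critical exponent is $4$, and for certain products of hypersurfaces. For elliptic paraboloids the conjecture follows from OpenAI's recent proof of local smoothing \cite{OpenAI}. For hyperbolic paraboloids see \cite{Hyp3} in three dimensions, and \cite{HI} for partial ranges in higher dimensions.

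The quaternionic Monge--Amp\`ere operator was brought into this subject in \cite{OpenAI}. As Wang's exposition \cite{Wang} explains, that argument integrates the Hessian of a Monge--Amp\`ere potential against a positive tensor with divergence-free columns. We use the same operator, though none of the results of \cite{OpenAI}. In our situation no positive tensor is available at the outset. We attach to $f$ a closed form $\alpha$ in a complex twisted in the manner of Witten \cite{Witten}, and to a set $E\subset\R^n$ a closed positive $2$-form $\Omega$. The density $\alpha\wedge\sigma\alpha\wedge\Omega^\ell$, where $\sigma$ is a quaternionic conjugation, has no sign. It acquires one after $\alpha$ is replaced by a cohomologous form which is primitive for $\Omega$, and this hardly changes its integral. The result is an inequality of the shape
\[ \int_E\abs{\E f}^2\lesssim R^\epsilon\int\abs{f(\eta)}^2\bigl(1+\gm(\eta)\bigr)\,d\eta \]
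for $E$ in a ball of radius $R$, where $\gm(\eta)$ is the mass of $\Omega^\ell$ on a quaternionic extension of the normal plane at $\eta$. This much holds for every quadratic surface. The hypotheses on $M$ are used in the estimate for $\gm$, which rests on the slicing inequality of \S\ref{slicing}.

Several other ingredients have close relatives elsewhere. The pluripotential theory is due to Alesker \cite{A1}, \cite{A2}, following Bedford and Taylor \cite{BT}, and the corresponding capacity is studied in \cite{WZ}. Its subadditivity does for us what counting coefficients does in the work of Dvir \cite{Dvir} and Arsovski \cite{Arsovski} on Kakeya sets. Hodge theory for the quaternionic Dolbeault complex is due to Verbitsky \cite{Verbitsky}, and our construction of primitive representatives adapts the $L^2$ method of Dinh and Nguy\^en \cite{DN}.

\subsection{Notation and basic definitions}
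\begin{defn}\label{triangular}
The family $M$ is {\em triangular} if there are $g,g'\in\GL_k(\R)$ such that $gM(t)g'$ is block lower triangular for all $t$, the $j$th diagonal block being multiplication by $\kappa_j(t)$ on $\R$ or on $\C=\R^2$. Here $\kappa_j$ is a real linear map from $\R^\ell$ to $\R$ or $\C$. We write $d_j\in\set{1,2}$ for the size of the block.
\end{defn}

In this case $\abs{P}$ is a constant multiple of $\prod_j\abs{\kappa_j}^{d_j}$. If $\ell=2$ and $P\neq0$, choose a basis $t_0,t_1$ of $\R^2$ with $M(t_0)$ invertible. The real Jordan form of $M(t_0)^{-1}M(t_1)$ shows that $M$ is triangular.

We use the following notation:
\begin{itemize}
\item $V=\R\times\C$ is Euclidean $3$-space, and $V^m=\R^m\otimes V$ has coordinates $(x,z)\in\R^m\times\C^m$. Real linear maps extend to these spaces. We identify $\R^m$ with $\set{z=0}$.
\item A {\em polydisc} of radius $\delta$ in $V^m$ is a product of closed balls of radius $\delta$ in $V$.
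\item $A^\delta$ is the closed $\delta$-neighborhood of a set $A$, and $\jap{w}=(1+\abs{w}^2)^{1/2}$. The dot product is complex bilinear.
\end{itemize}
Exponents written $C$ depend only on dimensions. Implied constants may also depend on $\Phi$, on a small parameter $\epsilon$, and on orders of differentiation or decay.

\section{Plurisubharmonic functions on $V^m$}

\subsection{The operators $D$ and $\Db$}
A {\em form} on $V^m$ is a function with values in the complex exterior algebra on the $2m$ symbols $dz_j,d\bar z_j$. (There are no symbols $dx_j$.) We integrate forms of top degree by declaring $\prod_j dz_j\wedge d\bar z_j$ to be Lebesgue measure on $V^m$. Put
\[ D=\sum_j\Bigl(dz_j\,\partial_{z_j}-\tfrac i2\,d\bar z_j\,\partial_{x_j}\Bigr),\qquad
\Db=\sum_j\Bigl(d\bar z_j\,\partial_{\bar z_j}-\tfrac i2\,dz_j\,\partial_{x_j}\Bigr). \]
These are anticommuting derivations of square zero. They commute with pullback by real linear maps, and they satisfy Stokes' formula. Let $\sigma$ be the conjugate-linear algebra automorphism with $\sigma dz_j=d\bar z_j$ and $\sigma d\bar z_j=-dz_j$. Then $\sigma D=\Db\sigma$ and $\sigma\Db=-D\sigma$.

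\begin{defn}
A $2$-form is {\em positive} if at each point it is a sum of terms $\theta\wedge\sigma\theta$ with $\theta$ a $1$-form. A smooth real function $u$ is {\em plurisubharmonic}, or psh, if $D\Db u$ is positive. We write $\MA(u)=(D\Db u)^m$ and $\omega=\sum_j dz_j\wedge d\bar z_j$.
\end{defn}

Under a suitable isometry $V\cong\HH/\R$, these are the usual notions on $\HH^m$, applied to functions which do not depend on the real parts of the variables. Up to normalization $D$ and $\Db$ are the operators $\partial$ and $\partial_J$ of \cite{AV}. Thus $u$ is psh exactly when
\[ \Delta_vu:=\sum_{e\in\set{1,\mathbf{i},\mathbf{j},\mathbf{k}}}\partial_{ve}^2u\geq0\qquad\text{for all }v\in\HH^m. \]
An upper semicontinuous function is called psh if it is subharmonic on every right quaternionic line. This class is stable under maxima, under real linear pullback, and under $\SO(V)$, which acts through conjugation by unit quaternions. A psh function is subharmonic in each variable $w_j\in V$ separately. The function $-1/\jap{w}$ is psh, because $\sum_e\abs{\operatorname{Im}ve}^2=3\abs{v}^2$ and $\sum_e(w\cdot ve)^2\leq\abs{w}^2\abs{v}^2$. The same calculation shows that $D\Db(-1/\jap{w})\gtrsim\omega$ on bounded sets. Finally, looking at the coefficients of $dz_i\wedge d\bar z_j$, we see that for smooth psh $u$
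\begin{equation}\label{oneone}
\text{the Hermitian matrix }\bigl(u_{z_i\bar z_j}+\tfrac14u_{x_ix_j}\bigr)\text{ is positive semidefinite.}
\end{equation}

\subsection{Some linear algebra}
\label{linear}
Let $N=2k+\ell$, and work at one point of $V^N$. Let $\Omega$ be {\em strictly} positive, meaning that $\Omega=\sum_{j=1}^N\theta_j\wedge\sigma\theta_j$, where the $\theta_j$ and $\sigma\theta_j$ form a basis of the $1$-forms. Two such bases differ by an element of the compact group $\Sp(N)$, so there is a well-defined norm for which the monomials in this basis are orthonormal. We write $\abs{\phi}_\Omega^2$ for the square of this norm multiplied by the density $\ell!\,\Omega^N/N!$. Any two strictly positive forms can be diagonalized simultaneously, so if $T^{-1}\Omega\leq\Omega'\leq T\Omega$, then $\abs{\phi}^2_\Omega$ and $\abs{\phi}^2_{\Omega'}$ agree up to a factor $T^C$.

For forms of degree $2k$, define the Hermitian pairing
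\[ [\phi,\psi]=(-1)^k\phi\wedge\sigma\psi\wedge\Omega^\ell. \]
Call $\phi$ {\em primitive} if $\Omega^{\ell+1}\wedge\phi=0$. The pointwise Hodge--Riemann relations read as follows.

\begin{lemma}\label{HR}
If $\phi$ is primitive then $[\phi,\phi]=\abs{\phi}_\Omega^2$. For every $\phi$ of degree $2k$ we have
$\abs{\phi}_\Omega^2\leq[\phi,\phi]+C\abs{\Omega^{\ell+1}\wedge\phi}_\Omega^2$.
\end{lemma}

\begin{proof}
The primitive forms are an irreducible representation of $\Sp(N)$, and both Hermitian forms are invariant. They agree on $\theta_1\wedge\dots\wedge\theta_{2k}$, which proves the first claim. In general write $\phi=\phi_0+\Omega\wedge\phi_1$ with $\phi_0$ primitive. The summands are orthogonal for both Hermitian forms, and $\Omega^{\ell+2}$ is injective in degree $2k-2$. This gives the second claim.
\end{proof}

\subsection{Capacity}
We need two results of Alesker. First, $\MA$ extends to continuous psh functions, with values in positive measures, and is weakly continuous under locally uniform convergence \cite{A1}. Second, the Dirichlet problem for $\MA(u)=0$ on a ball of $\HH^m$, with continuous boundary values, is solved by the Perron envelope, and this is continuous \cite{A2}. From the first result and Stokes' formula one deduces as in \cite{BT} that $\MA(u+v)\geq\MA(u)+\MA(v)$, and also the comparison principle: if $u,v$ are continuous psh functions on $V^m$ and $\set{u<v}$ is bounded, then $\int_{u<v}\MA(v)\leq\int_{u<v}\MA(u)$.

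\begin{defn}
The {\em capacity} $\Cp A$ of a Borel set $A\subset V^m$ is the supremum of $\int_A\MA(v)$ over all continuous psh functions $v\from V^m\to[-1,0]$.
\end{defn}

Capacity is monotone, subadditive and translation invariant. A change of variables gives $\Cp(gA)=\abs{\det g}\Cp A$ for $g\in\GL_m(\R)$.

\begin{prop}\label{extremal}
Let $K\subset V^m$ be a finite union of polydiscs of radius $\delta$. There is a smallest function $W_K\geq0$ such that $-W_K$ is psh and $W_K\geq1$ on $K$. It has the following properties.
\begin{enumerate}
\item $W_K\leq1$, and $W_K$ is $O(1/\delta)$-Lipschitz. If $K$ lies in the ball of radius $R$ about $0$, then $W_K(w)\lesssim\jap{w/R}^{-1}$.
\item The measure $\nu_K=\MA(-W_K)$ is supported on $K$ and has mass $\Cp K$.
\item $\Cp\set{W_K\geq\tau}\leq\tau^{-m}\Cp K$ for $\tau>0$.
\end{enumerate}
\end{prop}

\begin{proof}
Take the supremum of all psh functions on $\HH^m$ which are at most $0$ everywhere and at most $-1$ over $K$. It is invariant under real translations, so its upper semicontinuous regularization $u$ is a psh function on $V^m$. For each polydisc of $K$, with center $c$, subharmonicity in one variable at a time gives $u(w)\leq-\prod_j\min(1,\delta/\abs{w_j-c_j})$. Hence $u$ is itself a competitor, and $W_K=-u$. The same bound shows that $u(\cdot+h)-C\abs{h}/\delta$ is a competitor for every $h$. So are $-1$ and $-2/\jap{w/R}$. This proves (1). Solving the Dirichlet problem on small balls off $K$ shows that $\nu_K$ vanishes there.

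Let $v$ be as in the definition of capacity, let $0<2\epsilon<\tau$, and put $v'=(\tau-2\epsilon)v-\epsilon$. The set $\set{u<v'}$ is bounded and contains $\set{W_K\geq\tau}$. The comparison principle now gives $\tau^m\Cp\set{W_K\geq\tau}\leq\nu_K(K)\leq\Cp K$. This is (3), and $\tau=1$ completes (2).
\end{proof}

In particular a polydisc of radius $\delta$ has capacity $c\delta^m$, with $0<c<\infty$.

\subsection{Smoothing with a variable radius}
The next lemma is a quaternionic version of a familiar construction in several complex variables (cf. \cite{Kiselman}). Let $\psi$ be a smooth probability density supported in the unit ball of $V^m$, which is a product of radial functions on the factors $V$.

\begin{lemma}\label{smoothing}
Let $\varrho>0$ be smooth with $-1/\varrho$ psh, and let $u$ be continuous. Then
\[ u_1(w)=\int u(w+\varrho(w)h)\psi(h)\,dh \]
is psh near any point $w$ such that $u$ is psh near the closed ball of radius $\varrho(w)$ about $w$.
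\end{lemma}

\begin{proof}
We may assume that $u$ is smooth. Fix $w$ and $v\in\HH^m$. Multiplying $v$ on the right by a unit quaternion does not change $\Delta_v$, so we may assume that $\partial_{ve}\varrho(w)=0$ for $e\neq1$. Put $a=\partial_v\varrho(w)$. For $e\neq1$ the image of $he$ in $V^m$ is the cross product $h\times e$, taken in each factor. Therefore $\Delta_vu_1(w)$ is the integral against $\psi$ of
\[ \Delta_{v+ah}u-\sum_{e\neq1}\bigl(2a\,u''(ve,h\times e)+a^2u''(h\times e,h\times e)\bigr)+(\Delta_v\varrho)\,u'(h), \]
the derivatives of $u$ being evaluated at $w+\varrho h$. The vector fields $L_e=(h\times e)\cdot\nabla_h$ generate rotations, which preserve $\psi(h)\,dh$. We have
\[ L_e\bigl(u'(ve)\bigr)=\varrho\,u''(ve,h\times e),\qquad
\sum_{e\neq1}L_e^2u=\varrho^2\sum_{e\neq1}u''(h\times e,h\times e)-2\varrho\,u'(h), \]
and both expressions integrate to zero. It follows that
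\[ \Delta_vu_1=\int(\Delta_{v+ah}u)\,\psi+\varrho^2\Delta_v(-1/\varrho)\int u'(h)\,\psi. \]
The last integral is nonnegative, since spherical means of subharmonic functions increase with the radius.
\end{proof}

\section{Slices of a set of small capacity}
\label{slicing}
In this section $d$ is $1$ or $2$. We identify $\R^d$ with $\R$ or $\C$, so that it acts on $V^d=\R^d\otimes V$ by multiplication. Put $I=[0,1)^d$, and let $T\geq2$.

\subsection{A Harnack inequality}
\begin{lemma}\label{harnack}
Let $W\geq0$ be a $T$-Lipschitz function on $V^d$ with $-W$ psh. If $v,y\in V^d$ satisfy $\frac12\leq\abs{v}\leq4$ and $\abs{y}\leq1$, then
\[ \int_IW(\eta v)\,d\eta\lesssim(\log T)^2\bigl(W(y)+1/T\bigr). \]
\end{lemma}

\begin{proof}
First let $W\geq0$ be $T$-Lipschitz and superharmonic on $\R^j$, with $j=3$ or $4$. Let $\Pi$ be a bounded piece of a plane of codimension two, and let $y$ lie in a bounded set. Smooth the area measure of $\Pi$ at scale $T^{-2}$. The Newtonian potential of the result is $O(\log T)\abs{\,\cdot-y}^{2-j}$ everywhere. Since $W$ is a nonnegative constant plus the potential of a positive measure, we get
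\begin{equation}\label{newton}
\int_\Pi W\lesssim(\log T)W(y)+1/T.
\end{equation}
This settles the case $d=1$.

Let $d=2$. The map $(x,z)\mapsto z_1+iz_2$ is a complex linear form on $V^2=\C\otimes V$, and its kernel $\Lambda$ has real dimension $4$. Up to scalars, the $\SO(V)$-translates of this form are all the isotropic forms. A line meets a conic in the complex projective plane, so one of them kills $v$. We may therefore assume that $\C v\subset\Lambda$. By Eq.~\eqref{oneone}, applied to the vector $(1,i)$, the function $W$ is superharmonic on $\Lambda$ for a fixed Euclidean metric. Now $\Lambda$ meets $V\times\set{y_2}$ in a line. Apply Eq.~\eqref{newton} in $\Lambda$, at each point of a unit segment of this line, and then apply it to that segment in $V\times\set{y_2}$.
\end{proof}

\subsection{The slicing inequality}
\begin{prop}\label{oneblock}
Let $\kappa\from\R^m\to\R^d$ be linear of norm at most $T$, and let $1/T\leq\rho\leq T$. Let $X$ be a compact subset of the ball of radius $T$ in $V^m\times V^d$, such that $\rho\leq\abs{\kappa(w)}\leq2\rho$ for all $(w,y)\in X$. Put $X_\eta=\set{w:(w,\eta\kappa(w))\in X}$. Then for some $\delta=T^{-C}$,
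\[ \int_I\Cp\bigl((X_\eta)^\delta\bigr)\,d\eta\lesssim(\log T)^C\rho^{-d}\Cp(X^{1/T}). \]
\end{prop}

\begin{proof}
After dividing $y$ and $\kappa$ by $\rho$ and replacing $T$ by a power, we may assume that $\rho=1$ and that $T$ is large. Fix a finite cover of the ball of radius $2T$ in $V^m$ by polydiscs of radius $\delta=T^{-3}$. For $\eta\in I$, let $A_\eta$ be the union of those which meet $(X_\eta)^\delta$. If $w\in A_\eta$, then $\frac12\leq\abs{\kappa(w)}\leq4$ and $(w,\eta\kappa(w))\in X^{1/(2T)}$. Extend $A_\eta$ to be $\Z^d$-periodic in $\eta$.

The idea is to take unions of random slices until capacity stops being nearly additive. Let $a_1,a_2,\dots$ and $a'_1,a'_2,\dots$ be independent uniform points of $I$, and put
\[ c_j=\EE\,\Cp\Bigl(\bigcup_{i\leq2^j}A_{a_i}\Bigr). \]
We have to bound $c_0$. If $X$ is nonempty then $\Cp(X^{1/T})\gtrsim T^{-m-d}$, so we may assume that $c_0\geq T^{-m-d}$. On the other hand $c_j\lesssim T^m$ for all $j$. Put $\theta=1/\log T$. There is thus a least $j$ with $c_{j+1}<2(1+\theta)^{-m-1}c_j$, and it satisfies
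\begin{equation}\label{cj}
j\lesssim\log T,\qquad c_j\gtrsim2^jc_0.
\end{equation}

Let $A=\bigcup_{i\leq2^j}A_{a_i}$ and $A'=A'(\eta)=\bigcup_{i\leq2^j}A_{\eta+a'_i}$. For each $\eta$ these two random sets are independent and have the same law. Testing the capacity of $A\cup A'$ with the function $\max(-W_A-W_{A'},-1-\theta)/(1+\theta)$ gives
\[ (1+\theta)^m\Cp(A\cup A')\geq\nu_A\set{W_{A'}<\theta}+\nu_{A'}\set{W_A<\theta}. \]
Taking expectations, we find that $(1+\theta)^mc_{j+1}\geq2c_j-2\theta^{-1}\EE\int W_{A'}\,d\nu_A$. By the choice of $j$,
\begin{equation}\label{overlap}
\EE\int W_{A'(\eta)}\,d\nu_A\geq\theta^2c_j/2.
\end{equation}

Consider the $2^{j+d}$ shears $(w,y)\mapsto(w,y-(a'_i-e)\kappa(w))$, with $i\leq2^j$ and $e\in\set{0,1}^d$. Let $Y$ be a union of polydiscs of radius $\delta$, taken from a fixed grid, which contains the images of $X^{1/(2T)}$ under these shears and lies in the union of the images of $X^{1/T}$. Shears preserve capacity, so $\Cp Y\lesssim2^j\Cp(X^{1/T})$. For $\eta\in I$ and $w\in A'(\eta)$ we have $(w,\eta\kappa(w))\in Y$. By minimality, $W_{A'(\eta)}(w)\leq W_Y(w,\eta\kappa(w))$ for all $w$. Integrate Eq.~\eqref{overlap} over $\eta$ and apply Lemma~\ref{harnack}, with $CT^3$ in place of $T$. The error term is absorbed on the left, and we obtain
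\[ c_j\lesssim(\log T)^4\,\EE\int W_Y\,d\mu, \]
where $\mu$ is the product of $\nu_A$ with Lebesgue measure on $\set{\abs{y}\leq1}$.

The test function $-\frac12(W_A(w)+\jap{y}^{-1})$ shows that $\mu\lesssim\Cp$ on Borel sets. By Prop.~\ref{extremal}, $\mu\set{W_Y\geq\tau}\lesssim\min(\Cp A,\tau^{-m-d}\Cp Y)$. Integrating in $\tau$ and using Jensen's inequality, we get
\[ c_j\lesssim(\log T)^4\,c_j^{1-1/(m+d)}\bigl(2^j\Cp(X^{1/T})\bigr)^{1/(m+d)}. \]
Together with Eq.~\eqref{cj}, this is the required bound for $c_0$.
\end{proof}

For $\eta\in\R^k$, the normal plane of $S$ at $\eta$ is $\set{(-M(t)\eta,t)}$. It extends to the subspace $\set{(-M(q)\eta,q):q\in V^\ell}$ of $V^n$.

\begin{prop}\label{allblocks}
Suppose that $M$ is triangular. Let $X$ be a compact subset of the ball of radius $T$ in $V^k\times V^\ell$, such that $\rho_j\leq\abs{\kappa_j(q)}\leq2\rho_j$ for all $(y,q)\in X$, where $1/T\leq\rho_j\leq T$. Put $X_\eta=\set{q:(-M(q)\eta,q)\in X}$ and $\rho=\prod_j\rho_j^{d_j}$. Then
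\[ \int_{[-2,2]^k}\Cp(X_\eta)\,d\eta\lesssim(\log T)^C\rho^{-1}\Cp(X^{1/T}). \]
\end{prop}

\begin{proof}
After linear changes of $y$ and $\eta$, the equation $y=-M(q)\eta$ reads, block by block, $y_j=\eta_j\kappa_j(q)+\sum_{i<j}M_{ji}(q)\eta_i$. A shear shows that Prop.~\ref{oneblock} holds for bounded translates of $I$, and hence for any fixed bounded range of $\eta_j$. Apply it to the variable $y_1$, with $w=(q,y_2,y_3,\dots)$. Then fix $\eta_1$, remove the terms $M_{j1}(q)\eta_1$ by a shear, and apply it to the variable $y_2$ of the slice, with $T$ replaced by a power. Continue through the blocks.
\end{proof}

\section{The twisted complex}
In this section $\Phi$ is arbitrary. Let $\X=V^k\times V^\ell\times\C^k$, with coordinates $y=(x,z)$, $q=(t,s)$ and $\xi$. Forms on $\X$ involve the differentials of the $N=2k+\ell$ complex coordinates $z,s,\xi$ and their conjugates. We define $D$, $\Db$, $\sigma$ and $\omega$ as on $V^N$, omitting the real coordinates which would accompany $\xi$, and we integrate against Lebesgue measure on $\X$. A {\em fiber} of $\X$ is a level set of $q$.

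\subsection{The form attached to a function on $S$}
\label{alphaf}
Let $F=-\frac12(z\cdot\xi+s\cdot\Phi(\xi))$, a holomorphic function, and put
\[ D_F=D+d\overline{F}\wedge,\qquad\Db_F=\Db+dF\wedge. \]
These operators anticommute and have square zero. We say that $\phi$ is {\em $F$-closed} if both of them kill it. Since $\sigma D_F=\Db_{-F}\sigma$ and $\sigma\Db_F=-D_{-F}\sigma$, the twists cancel in a product $\phi\wedge\sigma\psi$. In particular, suppose that $\psi$ is $F$-closed and that $D\Omega=\Db\Omega=0$. Then for a function $\chi$ and a form $\beta$ of degree $2k-2$, Stokes' formula gives
\begin{equation}\label{stokes}
\int\chi\,[D_F\Db_F\beta,\psi]=\int[D\Db\chi\wedge\beta,\psi],
\end{equation}
as long as there is enough decay.

For $\eta\in\R^k$ and $\lambda>0$, define
\[ a=\lambda^{1/2}(\eta-\xi),\qquad b=\lambda^{-1/2}\bigl(z+\tfrac12M(s)(\eta+\xi)\bigr). \]
Then $(z,s,\xi)\mapsto(b,s,a)$ is a holomorphic change of coordinates with Jacobian $\pm1$, and $a\cdot b=z\cdot\eta+s\cdot\Phi(\eta)+2F$. Consider forms $e^{i(x\cdot\eta+t\cdot\Phi(\eta))}\phi$ with $\phi$ independent of $x$. In the new coordinates, the twisted operators act on $\phi$ as $D_F=D_1+D_2$ and $\Db_F=\Db_1+\Db_2$, where $D_2,\Db_2$ are the untwisted operators in the variable $q$, and
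\[ D_1=\partial_{a,b}+\tfrac12d(\overline{a\cdot b}),\qquad\Db_1=\bar\partial_{a,b}+\tfrac12d(a\cdot b). \]
Put
\[ G_{\eta,\lambda}=e^{-(\abs{a}^2+\abs{b}^2)/2}\prod_{j=1}^k(da_j-d\bar b_j)\wedge(db_j-d\bar a_j). \]
Both $D_1$ and $\Db_1$ carry the Gaussian factor to a combination of the $1$-forms which appear in the product, so they kill $G_{\eta,\lambda}$.

\begin{defn}
For $f\in C_c^\infty(\R^k)$, let
$\alpha_\lambda(f)=\int f(\eta)e^{i(x\cdot\eta+t\cdot\Phi(\eta))}G_{\eta,\lambda}\,d\eta$.
\end{defn}

This is an $F$-closed form of degree $2k$. It is of Schwartz class along the fibers, locally uniformly in $q$. We restrict forms to a fiber by setting $ds=d\bar s=0$.

\begin{lemma}\label{pairing}
On each fiber, $\int\alpha_\lambda(f)\wedge\sigma\alpha_1(g)=(-8\pi^3)^k\int f\bar g$.
\end{lemma}

\begin{proof}
By Plancherel's theorem in $x$, it suffices to show that $\int G_{\eta,\lambda}\wedge\sigma G_{\eta,1}=(-4\pi^2)^k$. Use the coordinates $a,b$ which belong to $\lambda=1$. The integrand is the product over $j$ of
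\[ -(2+\lambda+\lambda^{-1})\,e^{-((1+\lambda)\abs{a_j}^2+(1+\lambda^{-1})\abs{b_j}^2)/2}\,da_j\wedge d\bar a_j\wedge db_j\wedge d\bar b_j, \]
and each factor has integral $-4\pi^2$.
\end{proof}

\subsection{A homotopy along the fibers}
\label{homotopysec}
Let $\lambda\geq1$. Write $\abs{\phi}_e$ for the norm in which the monomials in
\[ \lambda^{-1/2}dz,\qquad\lambda^{-1/2}ds,\qquad\lambda^{1/2}d\xi \]
and their conjugates are orthonormal.

\begin{lemma}\label{homotopy}
There is an operator $H$ from degree $2k$ to degree $2k-2$, acting fiber by fiber, with the following properties.
\begin{enumerate}
\item If $\gamma=D_F\Db_F\beta$ with $\beta\in C_c^\infty$, then $H\gamma$ is a Schwartz form and $\gamma=D_F\Db_FH\gamma$.
\item On each fiber with $\abs{s}\leq\lambda$, we have $\int\abs{H\phi}_e^2\lesssim\int\abs{\jap{\nabla_x}^{4\ell}\phi}_e^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
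Take the Fourier transform in $x$, and at frequency $\eta$ use the coordinates of \S\ref{alphaf}. Form the adjoints of $D_1$ and $\Db_1$ on $\C^{2k}$, with $da,db,d\bar a,d\bar b$ orthonormal. A direct calculation gives the anticommutators $\{D_1,\Db_1^*\}=\{\Db_1,D_1^*\}=0$ and $\{D_1,D_1^*\}=\{\Db_1,\Db_1^*\}=\Box$. Here $\Box$ is the sum over $j$ of
\[ -\partial_{a_j}\partial_{\bar a_j}-\partial_{b_j}\partial_{\bar b_j}+\tfrac14(\abs{a_j}^2+\abs{b_j}^2)+\tfrac12\bigl(d\bar a_j\,\iota_{b_j}+d\bar b_j\,\iota_{a_j}+da_j\,\iota_{\bar b_j}+db_j\,\iota_{\bar a_j}\bigr), \]
and $\iota$ denotes contraction. The scalar part of each summand is a harmonic oscillator with lowest eigenvalue $1$. The matrix part has lowest eigenvalue $-1$, attained only on $(da_j-d\bar b_j)\wedge(db_j-d\bar a_j)$. Hence $\Box$ is invertible in degrees less than $2k$, and we may put $H=\Box^{-2}\Db_1^*D_1^*$.

The two adjoints anticommute with $D_2$ and $\Db_2$. It follows that $\Box$ commutes with $D_F$ and $\Db_F$, and that $D_F\Db_F\Db_1^*D_1^*=\Box^2$ on $F$-closed forms. Applying this to $D_F\Db_F\Box^{-2}\beta$ gives the identity in (1). The inverse of $\Box$ and our polynomial change of coordinates preserve the Schwartz class, so (1) is proved.

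For (2) we must change frames. Let
\[ db^\circ=db-\tfrac12M(\lambda^{-1/2}ds)(2\eta-\lambda^{-1/2}a)=\lambda^{-1/2}\bigl(dz+\tfrac12M(s)d\xi\bigr). \]
When $\abs{s}\leq\lambda$, the frame $\lambda^{-1/2}ds,da,db^\circ$ defines a norm comparable to $\abs{\cdot}_e$. Write our operators in this frame. The contractions are unchanged. The derivatives in $a,\bar a$ change by bounded constant matrices, and exterior multiplication by $db,d\bar b$ changes by matrices of size $O(\jap{\eta}+\abs{a})$ which are affine in $a,\bar a$. Each of these corrections raises the degree in $ds,d\bar s$. Thus $\Box=\Box^\circ+Q$, where $\Box^\circ$ is given by the formula above in the new frame, and $Q$ raises the degree in $ds,d\bar s$. As a polynomial in $a,b$, their conjugates and the corresponding derivatives, $Q$ has degree at most one and coefficients $O(\jap{\eta})$, while $\Db_1^*D_1^*$ has degree two and coefficients $O(1)$. The inverse of the oscillator $\Box^\circ$, composed with any such polynomial of degree at most two, is bounded on $L^2$. The finite expansion
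\[ \Box^{-1}=\sum_{j=0}^{2\ell}\bigl(-(\Box^\circ)^{-1}Q\bigr)^j(\Box^\circ)^{-1} \]
now shows that $H$ has norm $O(\jap{\eta}^{4\ell})$ at frequency $\eta$.
\end{proof}

\subsection{Primitive representatives}
Let $\Omega$ be a smooth $2$-form on $\X$ with $D\Omega=\Db\Omega=0$, which lies between two positive multiples of $\omega$. Put $\norm{\phi}^2=\int\abs{\phi}_\Omega^2$. Let $\B^j$ be the $L^2$ closure of the space of forms $D_F\Db_F\beta$ of degree $j$, with $\beta\in C_c^\infty$.

\begin{prop}\label{lefschetz}
Multiplication by $\Omega^{\ell+1}$ is a bijection $\B^{2k}\to\B^{2k+2\ell+2}$, and $\norm{\gamma}\leq C\norm{\Omega^{\ell+1}\wedge\gamma}$ for $\gamma\in\B^{2k}$. Suppose further that $\pm\partial\Omega\leq C_j\Omega$ for every partial derivative $\partial$ of order $j$ in $x$. Then
\[ \norm{\nabla_x^j\gamma}\lesssim\sum_{i\leq j}\norm{\nabla_x^i(\Omega^{\ell+1}\wedge\gamma)}, \]
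with a constant which depends on $\Omega$ only through $C_1,\dots,C_j$.
\end{prop}

\begin{proof}
By Eq.~\eqref{stokes} with $\chi=1$, we have $\int[\gamma,\gamma]=0$ on $\B^{2k}$. Lemma~\ref{HR} gives the first inequality, so the map is injective with closed image.

For surjectivity, let $\mu$ be an $L^2$ form of degree $2k-2$ such that $\phi\mapsto\int\phi\wedge\sigma\mu$ vanishes on the image. This means that the distribution $\gamma'=D_F\Db_F\mu$ is primitive. It is enough to show that $\gamma'=0$, for then the functional vanishes on all of $\B^{2k+2\ell+2}$.

We claim that $(D_F,\Db_F)$ has injective symbol on the bundle of primitive forms. At a nonzero real covector, the symbol is exterior multiplication by a pair $\theta,\sigma\theta$ with $\theta\neq0$. A form $\phi$ killed by both is divisible by $\theta\wedge\sigma\theta$, so that $[\phi,\phi]=0$. If $\phi$ is also primitive, then $\phi=0$ by Lemma~\ref{HR}. Since $\gamma'$ is $F$-closed, elliptic regularity now shows that it is smooth. Let $\chi$ be the fourth power of a standard cutoff at scale $T$ in all variables, so that $D\Db\chi=O(T^{-2}\chi^{1/2})$. By Eq.~\eqref{stokes},
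\[ \int\chi\abs{\gamma'}_\Omega^2=\int[D\Db\chi\wedge\mu,\gamma']\leq C_\Omega T^{-2}\norm{\mu}\Bigl(\int\chi\abs{\gamma'}_\Omega^2\Bigr)^{1/2}. \]
Letting $T\to\infty$ gives $\gamma'=0$.

Finally, $\B^{2k}$ is invariant under translations in $x$. Applying the first inequality to difference quotients shows inductively that the derivatives $\nabla_x^j\gamma$ lie in $\B^{2k}$ whenever the right side of the second inequality is finite. Applying it to these derivatives, and using the Leibniz rule, gives the stated bound.
\end{proof}

\section{The restriction estimate}

\subsection{The main theorem}
\begin{Theorem}\label{mainthm}
Suppose that $S$ is well curved, and that either $\ell\leq2$ or $M$ is triangular. Then for every $p>2n/k$, and all $f$ supported in $[-1,1]^k$,
\[ \norm{\E f}_{L^p(\R^n)}\leq C_p\norm{f}_{L^{2n/k}}. \]
\end{Theorem}

We have seen that $M$ is triangular in either case. In \S\ref{removal} we deduce the theorem from the following local statement.

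\begin{prop}\label{local}
Under the same hypotheses, let $E$ be a $1$-separated subset of a ball of radius $R\geq1$ in $\R^n$. Then for every $\epsilon>0$,
\[ \sum_{w\in E}\abs{\E f(w)}^2\lesssim R^\epsilon(\#E)^{\ell/n}\norm{f}_{L^{2n/k}}^2. \]
\end{prop}

We may assume that $E$ is nonempty, that $R$ is large, that the ball is centered at $0$, and that $\norm{f}_{L^{2n/k}}=1$. Smoothly cut off the Fourier transform of $f$ at a large multiple of $R$, and then multiply $f$ by a bump function which equals $1$ near $[-1,1]^k$. By nonstationary phase, this changes $\E f$ by $O(R^{-n})$ on the ball. So we may assume instead that
\begin{equation}\label{fsmooth}
f\in C_c^\infty([-2,2]^k),\qquad\norm{f}_{L^{2n/k}}\lesssim1,\qquad\abs{\nabla^jf}\lesssim R^{k+j}.
\end{equation}

Put $r=R^\epsilon$ with $\epsilon$ small, $L=R^{C_0}$ and $\lambda=L^{3/2}$. Here $C_0$ is large in terms of $k$ and $\ell$, and the exponents $C$ below do not depend on it. Let $\chi(q)=\chi_0(q/L)$, where $0\leq\chi_0\leq1$ is smooth, equals $1$ for $\abs{q}\leq1$, and vanishes for $\abs{q}\geq2$. Let $\alpha=\alpha_\lambda(f)$. From $E$ we will construct a positive form $\Omega$, a weight $\gm\geq0$, and a correction $\tilde\alpha$ of $\alpha$. The proof then consists of four facts:
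\begin{enumerate}
\item $\int_{E^1\cap\R^n}\abs{\E f}^2\lesssim r^C\int\chi[\tilde\alpha,\tilde\alpha]+1$.
\item $\int\chi[\alpha,\alpha]=c\int\abs{f}^2\gm+O(1)$, where $c>0$ depends only on $k$.
\item $\int\chi[\tilde\alpha,\tilde\alpha]=\int\chi[\alpha,\alpha]+O(1)$.
\item $\int_{[-2,2]^k}\gm^{n/\ell}\lesssim r^C\#E$.
\end{enumerate}
Only the last of these uses the hypotheses on $M$. Granting them, H\"older's inequality gives $\int_{E^1\cap\R^n}\abs{\E f}^2\lesssim r^C(\#E)^{\ell/n}$. The same bound holds for derivatives of $\E f$, since these come from multiplying $f$ by polynomials. Sobolev's inequality on unit balls then yields Prop.~\ref{local}.

\subsection{The construction of $\Omega$, $\gm$ and $\tilde\alpha$}
Let $K'$ and $K$ be the unions of the polydiscs in $V^n$ centered on $E$, of radii $r$ and $2r$ respectively. By subadditivity,
\begin{equation}\label{capK}
\Cp K\lesssim r^n\#E.
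\end{equation}
Put $\varrho(w)=\jap{w/R}$.

\begin{lemma}\label{potential}
There is a smooth psh function $U$ on $V^n$ such that:
\begin{enumerate}
\item $-W_K\leq U\leq0$.
\item $\abs{\nabla^jU}\lesssim\varrho^{-1-j}$ for all $j\geq0$.
\item $\pm\partial(D\Db U)\lesssim D\Db U$ for every partial derivative $\partial$, of any order.
\item $D\Db U\gtrsim r^{-3}\omega$ on $K'$.
\end{enumerate}
\end{lemma}

\begin{proof}
For small $c>0$, the psh function
\[ u_0(w)=-\frac{c}{\log R}\sum_{j=1}^n\int_{-2R}^{2R}\frac{d\tau}{(r^2+\abs{w_j-\tau}^2)^{1/2}} \]
takes values in $[-1,0]$, and $u_0-r^{-3}\abs{w}^2$ is psh near $K$. Let $u=\max(-W_K,u_0)$, which equals $u_0$ on $K$. Form $u_1$ as in Lemma~\ref{smoothing}. It is psh, and $u\leq u_1\leq0$. It satisfies (2), because $\abs{u}\lesssim1/\varrho$ and $\abs{\nabla^j\varrho}\lesssim\varrho^{1-j}$. The smoothing carries $\abs{w}^2$ to $\abs{w}^2+c'\varrho^2$ with $c'>0$. So Lemma~\ref{smoothing}, applied to $u-r^{-3}\abs{w}^2$, shows that $D\Db u_1\gtrsim r^{-3}\omega$ on $(K')^1$.

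Let $U$ be the convolution of $u_1$ with the probability density proportional to $\prod_je^{-\jap{w_j}}$. This preserves (1), (2) and (4). Every derivative of the density is bounded by a multiple of the density, which gives (3).
\end{proof}

For a function $u$ on $V^n$, write $u_\eta(q)=u(-M(q)\eta,q)$. Define
\[ \gm(\eta)=\int_{V^\ell}\chi\,\MA(U_\eta). \]
Next put $U'=U+R^{-3\ell}L^{-3}(\abs{z}^2+\abs{s}^2)$, and on $\X$ let
\[ \Omega=D\Db(U'+\abs{\xi}^2)=D\Db U'+\omega_\xi,\qquad\omega_\xi=\sum_jd\xi_j\wedge d\bar\xi_j. \]
Then $L^{-C}\omega\leq\Omega\lesssim\omega$, and Prop.~\ref{lefschetz} applies with constants $C_j$ independent of $R$. The form
\[ D_F\Db_F\bigl(\chi(q/8)\,(U'+\abs{\xi}^2)\,\alpha\wedge\Omega^\ell\bigr) \]
lies in $\B^{2k+2\ell+2}$, and it equals $\Omega^{\ell+1}\wedge\alpha$ for $\abs{q}\leq8L$. By Plancherel's theorem, its $x$-derivatives of every order have norm $O(L^C)$, with $C$ independent of the order. Write this form as $-\Omega^{\ell+1}\wedge\gamma$ with $\gamma\in\B^{2k}$, and set $\tilde\alpha=\alpha+\gamma$. Then $\tilde\alpha$ is primitive for $\abs{q}\leq8L$, and
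\begin{equation}\label{crude}
\norm{\nabla_x^j\gamma}\lesssim L^C\qquad\text{for all }j\geq0,
\end{equation}
where again $C$ does not depend on $j$.

\subsection{$\tilde\alpha$ controls $\E f$}
Fix a fiber with $\abs{s}\leq1$, and a point $x_0\in\R^k$. Let $g(\eta)=\psi(\eta)e^{-i(x_0\cdot\eta+t\cdot\Phi(\eta))}$, where $\psi$ is a real bump function equal to $1$ on $[-2,2]^k$. On this fiber $\alpha_1(g)$ is $O(\jap{(x-x_0,z,\xi)}^{-J})$ for every $J$. On almost every fiber, $\gamma$ is an $L^2$ limit of exact forms, and so $\int\gamma\wedge\sigma\alpha_1(g)=0$ for all $x_0$. Lemma~\ref{pairing} gives
\[ \int\tilde\alpha\wedge\sigma\alpha_1(g)=(-8\pi^3)^k\,\E f(x_0,t), \]
and hence
\[ \abs{\E f(x_0,t)}^2\lesssim\int\abs{\tilde\alpha}_\omega^2\,\jap{(x-x_0,z,\xi)}^{-J}\,dx\,dz\,d\xi. \]
Integrate over $(x_0,t)\in E^1\cap\R^n$ and $\abs{s}\leq1$. The region $\abs{(x-x_0,z)}\geq r/2$ contributes $O(r^{-J/2}L^C)$, which is $O(1)$ for large $J$. The rest lies in $K'\times\C^k$, where $\chi=1$ and $r^{-3}\omega\lesssim\Omega\lesssim\omega$. It therefore contributes $O(r^C)\int\chi\abs{\tilde\alpha}_\Omega^2$. Since $\tilde\alpha$ is primitive on the support of $\chi$, Lemma~\ref{HR} turns this into fact (1).

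\subsection{The integral of $[\alpha,\alpha]$}
\label{flux}
Let $\Sigma\subset\X$ be the shell $L/2\leq\abs{q}\leq4L$. By Lemma~\ref{potential}(2), $\Omega$ agrees on $\Sigma$, up to a factor $R^C$, with $\lambda^{-1}$ times the standard positive form in the frame of \S\ref{homotopysec}. (This is the reason for the choice $\lambda^2=L^3$.) Thus for $\phi$ of degree $2k$,
\begin{equation}\label{comparison}
R^{-C}\abs{\phi}_\Omega^2\lesssim L^{-3\ell}\abs{\phi}_e^2\lesssim R^C\abs{\phi}_\Omega^2\qquad\text{on }\Sigma.
\end{equation}

On $\Sigma$ the form $\alpha$ concentrates along the normal planes. To see this, introduce coordinates $\eta_0,\upsilon\in\R^k$ and $y'=(x',z')\in V^k$ by
\[ \xi=\eta_0+i\lambda^{-1/2}\upsilon,\qquad y=-M(q)\eta_0+\lambda^{1/2}y', \]
so that $dy\,d\xi=\lambda^k\,dy'\,d\upsilon\,d\eta_0$. In the integral defining $\alpha$, substitute $\eta=\eta_0+\lambda^{-1/2}\zeta$. Then
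\[ a=\zeta-i\upsilon,\qquad b=z'+\frac{M(s)(\zeta+i\upsilon)}{2\lambda}, \]
and the phase is $\vartheta+x'\cdot\zeta+\zeta\cdot M(t)\zeta/(2\lambda)$, with $\vartheta$ real and independent of $\zeta$. We have $\abs{q}/\lambda\lesssim L^{-1/2}$. Also $db$ differs from $db^0=\lambda^{-1/2}(dz+M(ds)\eta_0)$ by $O(L^{-1/2}\jap{(\zeta,\upsilon)})$ in the norm $\abs{\cdot}_e$.

Now replace $b$ by $z'$, $db$ by $db^0$ and $f(\eta)$ by $f(\eta_0)$, and drop the quadratic term of the phase. By Eq.~\eqref{fsmooth}, this changes the amplitude of $e^{ix'\cdot\zeta}$, and each of its $\zeta$-derivatives, by $O(R^CL^{-1/2})$ times a Gaussian in $(\zeta,\upsilon,z')$. The change vanishes unless $\abs{\eta_0}\lesssim\jap{\zeta}$. Integrating in $\zeta$, we find that for every $J$
\begin{equation}\label{asymptotic}
\alpha=(2\pi/\lambda)^{k/2}e^{i\vartheta}\Bigl(f(\eta_0)e^{-(\abs{y'}^2+\abs{\upsilon}^2)/2}\,\Theta+O\bigl(R^CL^{-1/2}\jap{(y',\upsilon,\eta_0)}^{-J}\bigr)\Bigr)
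\end{equation}
in the norm $\abs{\cdot}_e$, where $\Theta=\prod_j(da_j-d\bar b_j^0)\wedge(db_j^0-d\bar a_j)$. Write $\norm{\cdot}_\Sigma$ for the norm restricted to $\Sigma$. From Eqs.~\eqref{comparison} and \eqref{asymptotic} we get
\begin{equation}\label{alphashell}
\norm{\alpha}_\Sigma\lesssim R^C.
\end{equation}

We turn to fact (2). By Plancherel's theorem, $\int\alpha\wedge\sigma\alpha\,dx$ is a superposition of the forms $G_{\eta,\lambda}\wedge\sigma G_{\eta,\lambda}$. These are divisible by every $d\xi_j\wedge d\bar\xi_j$, so $\int\chi\,\alpha\wedge\sigma\alpha\wedge\omega_\xi^\ell=0$. The difference $\Omega^\ell-\omega_\xi^\ell$ is divisible by $D\Db U'$, and Stokes' formula gives
\[ \int\chi[\alpha,\alpha]=(-1)^k\int\alpha\wedge\sigma\alpha\wedge\Psi,\qquad\Psi=U'\,D\Db\chi\wedge\sum_{j=0}^{\ell-1}\Omega^j\wedge\omega_\xi^{\ell-1-j}. \]
The form $\Psi$ is supported in $\Sigma$, and its coefficients do not depend on $\xi$. By Lemma~\ref{potential}(2),
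\[ \abs{\Psi}_e+L\abs{\nabla_y\Psi}_e\lesssim R^C\lambda^{-\ell}\jap{z/L}^2. \]
A top form of norm one for $\abs{\cdot}_e$ is $\lambda^{-\ell}$ times Lebesgue measure, and $q$ ranges over a set of measure $O(\lambda^{2\ell})$. So we may replace $\alpha$ by the main term of Eq.~\eqref{asymptotic}, and evaluate $\Psi$ at $y'=0$, with a total error of $O(R^C\lambda^{1/2}/L)=O(R^CL^{-1/4})$. This is $O(1)$ for large $C_0$.

We have $(-1)^k\Theta\wedge\sigma\Theta=4^k\prod_jda_j\wedge d\bar a_j\wedge db_j^0\wedge d\bar b_j^0$. Multiplying $\Psi$ by this form has the effect of setting $d\xi=0$ and $dz=-M(ds)\eta_0$ in $\Psi$. After integrating the Gaussian, we are left with
\[ c\int\abs{f(\eta)}^2\int_{V^\ell}U'_\eta\,D\Db\chi\wedge(D\Db U'_\eta)^{\ell-1}\,d\eta. \]
On the support of $D\Db\chi$ we have $U_\eta=O(R/L)$ and $D\Db U_\eta=O(R^3/L^3)$. Hence replacing $U'$ by $U$ changes the inner integral by $O(1)$. It then equals $\gm(\eta)$ by Stokes' formula, and fact (2) follows.

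\subsection{The correction $\gamma$ is negligible}
\begin{lemma}\label{boundary}
Let $\chi_1$ be a fixed smooth compactly supported function of $q/L$, whose gradient is supported in a subshell $\Sigma'\subset\Sigma$. For $\phi=\alpha$ and for $\phi=\gamma$,
\[ \Bigl|\int\chi_1[\gamma,\phi]\Bigr|\lesssim R^CL^{-1/2}\norm{\gamma}_{\Sigma'}\norm{\phi}_{\Sigma'}+1. \]
\end{lemma}

\begin{proof}
We claim that
\[ \int\chi_1[\gamma,\phi]=\int[D\Db\chi_1\wedge H\gamma,\phi]. \]
With $D_F\Db_F\beta$ in the first argument in place of $\gamma$, this follows from Lemma~\ref{homotopy}(1) and Eq.~\eqref{stokes}. We may pass to the $L^2$ limit by Lemma~\ref{homotopy}(2), because $H$ commutes with $\nabla_x$ and all $x$-derivatives of $\phi$ are square integrable on $\Sigma$.

Now $\abs{D\Db\chi_1}_e\lesssim\lambda/L^2=L^{-1/2}$. Split $\gamma$ into its parts of frequency at most $R$ and greater than $R$ in $x$. By Lemma~\ref{homotopy}(2) and Eq.~\eqref{comparison}, the first part contributes $O(R^CL^{-1/2}\norm{\gamma}_{\Sigma'}\norm{\phi}_{\Sigma'})$. By Eq.~\eqref{crude}, the second contributes $O(R^{-J}L^C)$ for every $J$.
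\end{proof}

Choose strictly increasing shells $\Sigma_0\subset\Sigma_1\subset\dots\subset\Sigma$, fixed in terms of $q/L$, with $\Sigma_0=\set{L\leq\abs{q}\leq2L}$. On $\Sigma$ we have $\Omega^{\ell+1}\wedge\gamma=-\Omega^{\ell+1}\wedge\alpha$. Multiply the inequality of Lemma~\ref{HR} for $\gamma$ by a nonnegative cutoff which equals $1$ on $\Sigma_j$ and is supported in $\Sigma_{j+1}$, and integrate. For large $C_0$, Lemma~\ref{boundary} and Eq.~\eqref{alphashell} give
\[ \norm{\gamma}_{\Sigma_j}^2\lesssim L^{-1/4}\norm{\gamma}_{\Sigma_{j+1}}^2+R^C. \]
Since $\norm{\gamma}\lesssim L^C$, a bounded number of iterations yields $\norm{\gamma}_{\Sigma_0}\lesssim R^C$. Apply Lemma~\ref{boundary} once more, with $\chi_1=\chi$. It shows that $\int\chi[\gamma,\alpha]$ and $\int\chi[\gamma,\gamma]$ are $O(R^CL^{-1/2}+1)=O(1)$. This is fact (3).

\subsection{The estimate for $\gm$}
Let $B\subset V^\ell$ be the ball $\abs{q}\leq2L$. For $\tau>0$, the test function $\max(U_\eta/(2\tau),-1)$ shows that $\MA(U_\eta)\leq(2\tau)^\ell\Cp$ on subsets of $\set{U_\eta>-2\tau}$. In particular the part of $B$ where $U_\eta>-2/L$ has mass $O(1)$. So does the part where some $\abs{\kappa_j(q)}\leq L^{-\ell}$, since $\kappa_j\neq0$ and this part has capacity $O(1)$.

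Cover the rest of $B$ by $O((\log L)^k)$ regions
\[ \Gamma=\set{q\in B:\rho_j\leq\abs{\kappa_j(q)}\leq2\rho_j\text{ for all }j},\qquad L^{-\ell}\leq\rho_j\lesssim L. \]
For such a region and for dyadic $\tau\in[1/L,1]$, let $X$ be the set of $(y,q)$ with $q\in\Gamma$ and $W_K(y,q)\geq\tau$. Since $U\geq-W_K$, we have, in the notation of Prop.~\ref{allblocks},
\begin{equation}\label{layers}
\gm(\eta)\lesssim1+\sum_{\Gamma,\tau}\tau^\ell\Cp(X_\eta).
\end{equation}

We bound each term in two ways. Put $\rho=\prod_j\rho_j^{d_j}$. By Prop.~\ref{extremal}, for $T=L^C$ the set $X$ lies in the ball of radius $T$, and $X^{1/T}\subset\set{W_K\geq\tau/2}$. So Props.~\ref{allblocks} and \ref{extremal} give
\begin{equation}\label{onaverage}
\int_{[-2,2]^k}\Cp(X_\eta)\,d\eta\lesssim r\rho^{-1}\tau^{-n}\Cp K.
\end{equation}
On the other hand, each of the three real components of a point of $\Gamma$ lies in the symmetric convex body
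\[ \Gamma_0=\set{t\in\R^\ell:\abs{t}\leq2L,\ \abs{\kappa_j(t)}\leq2\rho_j\text{ for all }j}. \]
Enclosing $\Gamma_0$ in an ellipsoid of comparable volume, we see that $\Cp\Gamma\lesssim\abs{\Gamma_0}$. On $\Gamma_0$ we have $\abs{P}\lesssim\rho$. As $S$ is well curved, Chebyshev's inequality gives $\abs{\Gamma_0}\lesssim L^\ell(\rho/L^k)^c$ for every $0<c<\ell/k$. Taking $c$ close enough to $\ell/k$, we get
\begin{equation}\label{pointwise}
\Cp(X_\eta)\leq\Cp\Gamma\lesssim r\rho^{\ell/k}.
\end{equation}
Multiply Eq.~\eqref{onaverage} by the $(k/\ell)$th power of Eq.~\eqref{pointwise}. The factors of $\rho$ cancel, and
\[ \int_{[-2,2]^k}\bigl(\tau^\ell\Cp(X_\eta)\bigr)^{n/\ell}\,d\eta\lesssim r^C\Cp K. \]
Fact (4) now follows from Eqs.~\eqref{layers} and \eqref{capK}. This completes the proof of Prop.~\ref{local}.

\subsection{Removing the factor $R^\epsilon$}
\label{removal}
We use the method of sparse balls, due to Tao \cite{Tao}. Note first that $t\mapsto M(t)$ is injective. Otherwise $P$ would be a form of degree $k$ in $\ell-1$ variables, and $S$ would not be well curved. For $w=(x,t)\in\R^n$, put $e_w(\eta)=e^{i(x\cdot\eta+t\cdot\Phi(\eta))}$. By van der Corput's estimate for quadratic phases, the mean of $e_w$ over a cube of side $\delta$ in $[-1,1]^k$ is $O((\delta^2\abs{w})^{-1/2})$.

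Let $p_0=2n/k$, with conjugate exponent $p_0'<2$, and let $\norm{f}_{L^{p_0}}=1$. Let $E$ be a finite $1$-separated set on which $\abs{\E f}\geq\tau$, and suppose that $Z=\#E\geq2$. Since $\E f$ is bounded, Thm.~\ref{mainthm} will follow once we show that $Z\lesssim\tau^{-p}$ for every $p>p_0$.

Fix a large integer $J$, and put $R_0=1$ and $R_{j+1}=(R_jZ)^6$. For each $w\in E$ there is a $j<J$ such that
\[ \#(E\cap B(w,R_{j+1}))\leq Z^{1/J}\,\#(E\cap B(w,R_j)). \]
Fix a value of $j$ which serves for at least $Z/J$ points, and choose among these a maximal $R_{j+1}$-separated subset $\set{w_i}$. The sets $E_i=E\cap B(w_i,R_j)$ are disjoint, and $Z'=\sum_i\#E_i$ is at least $Z^{1-1/J}/J$. Let $g_i=\sum_{w\in E_i}c_we_w$, where $\abs{c_w}=1$ and $c_w\E f(w)\geq\tau$. By Prop.~\ref{local}, the Cauchy--Schwarz inequality and duality,
\[ \norm{g_i}_{L^{p_0'}}\lesssim R_j^\epsilon(\#E_i)^{1/p_0'}. \]

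Divide $[-1,1]^k$ into cubes of side comparable to $(R_jZ)^{-2}$. On each cube $g_i$ is a constant multiple of $e_{w_i}$, up to errors whose sum over $i$ is $O(1/Z)$. For $i\neq i'$ the mean of $e_{w_i}\overline{e_{w_{i'}}}$ over the cube is also $O(1/Z)$, so these exponentials are almost orthogonal there. Since $p_0'<2$, summing over the cubes gives
\[ \Bigl\lVert\sum_ig_i\Bigr\rVert_{L^{p_0'}}^{p_0'}\lesssim\sum_i\norm{g_i}_{L^{p_0'}}^{p_0'}+1. \]
Pairing with $f$, we find that $\tau Z'\lesssim R_j^\epsilon(Z')^{1/p_0'}$. Finally, $R_j$ is at most a power of $Z$ which depends only on $J$. Taking $J$ large and then $\epsilon$ small gives $Z\lesssim\tau^{-p}$, and Thm.~\ref{mainthm} is proved.

\begin{thebibliography}{GGO23}

\bibitem[Ale03a]{A1} S.~Alesker, \emph{Non-commutative linear algebra and plurisubharmonic functions of quaternionic variables}, Bull. Sci. Math. \textbf{127} (2003).

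\bibitem[Ale03b]{A2} S.~Alesker, \emph{Quaternionic Monge--Amp\`ere equations}, J. Geom. Anal. \textbf{13} (2003).

\bibitem[AV06]{AV} S.~Alesker and M.~Verbitsky, \emph{Plurisubharmonic functions on hypercomplex manifolds and HKT-geometry}, J. Geom. Anal. \textbf{16} (2006).

\bibitem[Ars24]{Arsovski} B.~Arsovski, \emph{The $p$-adic Kakeya conjecture}, J. Amer. Math. Soc. \textbf{37} (2024).

\bibitem[BLL17]{BLL} J.-G.~Bak, J.~Lee and S.~Lee, \emph{Bilinear restriction estimates for surfaces of codimension bigger than 1}, Anal. PDE \textbf{10} (2017).

\bibitem[BT82]{BT} E.~Bedford and B.~A.~Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. \textbf{149} (1982).

\bibitem[Chr82]{Christ} M.~Christ, \emph{Restriction of the Fourier transform to submanifolds of low codimension}, Ph.D. thesis, University of Chicago, 1982.

\bibitem[DN06]{DN} T.-C.~Dinh and V.-A.~Nguy\^en, \emph{The mixed Hodge--Riemann bilinear relations for compact K\"ahler manifolds}, Geom. Funct. Anal. \textbf{16} (2006).

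\bibitem[Dvi09]{Dvir} Z.~Dvir, \emph{On the size of Kakeya sets in finite fields}, J. Amer. Math. Soc. \textbf{22} (2009).

\bibitem[GGO23]{GGO} S.~Gan, L.~Guth and C.~Oh, \emph{Restriction estimates for quadratic manifolds of arbitrary codimensions}, preprint, 2023.

\bibitem[GO22]{GuoOh} S.~Guo and C.~Oh, \emph{Fourier restriction estimates for surfaces of co-dimension two in $\R^5$}, J. Anal. Math. \textbf{148} (2022).

\bibitem[HI22]{HI} J.~Hickman and M.~Iliopoulou, \emph{Sharp $L^p$ estimates for oscillatory integral operators of arbitrary signature}, Math. Z. \textbf{301} (2022).

\bibitem[Hyp26]{Hyp3} \emph{Fourier restriction for the hyperbolic paraboloid in three dimensions}, arXiv:2612.41542.

\bibitem[Kis94]{Kiselman} C.~O.~Kiselman, \emph{Attenuating the singularities of plurisubharmonic functions}, Ann. Polon. Math. \textbf{60} (1994).

\bibitem[LL22]{LeeLee} J.~Lee and S.~Lee, \emph{Restriction estimates to complex hypersurfaces}, J. Math. Anal. Appl. \textbf{506} (2022).

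\bibitem[Moc96]{Mockenhaupt} G.~Mockenhaupt, \emph{Bounds in Lebesgue spaces of oscillatory integral operators}, Habilitationsschrift, Universit\"at Siegen, 1996.

\bibitem[Ope26]{OpenAI} OpenAI, manuscript on the local smoothing conjecture for the wave equation in all dimensions, 2026.

\bibitem[Tao99]{Tao} T.~Tao, \emph{The Bochner--Riesz conjecture implies the restriction conjecture}, Duke Math. J. \textbf{96} (1999).

\bibitem[Ver02]{Verbitsky} M.~Verbitsky, \emph{Hyperk\"ahler manifolds with torsion, supersymmetry and Hodge theory}, Asian J. Math. \textbf{6} (2002).

\bibitem[WZ15]{WZ} D.~Wan and W.~Zhang, \emph{Quasicontinuity and maximality of quaternionic plurisubharmonic functions}, J. Math. Anal. Appl. \textbf{424} (2015).

\bibitem[Wan26]{Wang} X.~Wang, \emph{OpenAI's proof of the local smoothing conjecture: A harmonic analytic perspective}, arXiv:2611.30274.

\bibitem[Wit82]{Witten} E.~Witten, \emph{Supersymmetry and Morse theory}, J. Differential Geom. \textbf{17} (1982).

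\end{thebibliography}

\end{document}
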